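\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\BN}[3]{\mathcal{M}^{#2}_{#1,#3}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\Nbar}{\overline{N}}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Dimensions of Brill--Noether loci via obstructed space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

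\begin{document}

\begin{abstract}
We determine the dimension of the Brill--Noether locus $\BN{g}{r}{d}$ whenever $d\le g-1$ and $0\le d-2r\le g/2-28\sqrt g$. As $g$ grows, this covers three quarters of all Brill--Noether loci. The dimension is $2g+2\floor{d/r}-5$, and the only component attaining it is a gonality locus. This follows from a theorem valid for every subvariety of $\M_g$ of dimension $\delta\ge 2g-1$: on its general curve, a complete series of rank at least three, degree at most $g-1$ and Clifford index at most $\delta/4-27\sqrt g$ is composed with a pencil, or has its residual series composed with a pencil. The constants $1/2$ and $1/4$ are optimal.
\end{abstract}

\maketitle

\section*{Introduction}

The Brill--Noether theorem \cite{GH} says that a general curve of genus $g$ carries a $g^r_d$ exactly when
\[
\rho(g,r,d)=g-(r+1)(g-d+r)
\]
is non-negative. When $\rho(g,r,d)<0$, the curves that do carry one form a proper closed subset $\BN{g}{r}{d}\subset\M_g$, the \emph{Brill--Noether locus}. By Clifford's theorem and Serre duality we may restrict to $2r\le d\le g-1$. The first thing one would like to know about this locus is its dimension.

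The expected codimension is $-\rho$. It is the true codimension for $r=1$, and for $-3\le\rho\le-1$ apart from small genus \cite{Ed,EH,St}. Nets can be handled through Severi varieties \cite{AC3}. Beyond these cases, recent work has mostly produced one well-behaved component. Pflueger \cite{Pf2} and Teixidor i Bigas \cite{Te} find a component of the expected dimension when $-\rho\le g-3$. Bud and Haburcak \cite{BH} obtain such components by a simpler degeneration when $-\rho\le\lceil g/2\rceil$, and they prove the non-containments of expected maximal loci that the expected dimensions predict. Auel, Haburcak and Knutsen \cite{AHK} then settled the Maximal Brill--Noether Loci Conjecture. These constructions give no upper bound for the other components, which can be much larger than expected; see \cite{Ke} for recent examples.

One source of large components is gonality. Taking $r$ times a pencil and adding base points shows that
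\[
\BN{g}{1}{\floor{d/r}}\subseteq\BN{g}{r}{d},
\]
and Auel, Haburcak and Larson \cite{AHL} use containments of this kind to distinguish Brill--Noether loci. We prove that this gonality locus is the largest component for nearly every Clifford index $d-2r$ below that of a general curve.

\begin{theoremintro}\label{thm:dim}
Let $r\ge1$ and $2r\le d\le g-1$. If $d-2r\le g/2-28\sqrt g$, then
\[
\dim\BN{g}{r}{d}=2g+2\floor{d/r}-5,
\]
and $\BN{g}{1}{\floor{d/r}}$ is the only component of this dimension. If $r\ge3$, every other component has dimension at most $2g-2$.
\end{theoremintro}

The proportion of pairs $(r,d)$ with $2r\le d\le g-1$ to which this applies tends to $3/4$. The closest earlier results are Castelnuovo's genus bound, which excludes birational series when $r$ is large compared with $d$, and Iliev's bound $3d+g-1-4r$ for the dimension of a family of birationally very ample special series, improved to $3d+g+1-5r$ in the very ample case (\cite{Il}, see \cite[Proposition 1.5]{BFK}). The first of Iliev's bounds is less than $2g-1$ only when $3d-4r<g$.

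Theorem \ref{thm:dim} is a consequence of a statement in refined Brill--Noether theory. The linear series on a general curve of fixed gonality are known \cite{JR,La,Pf1}. We describe the series of small Clifford index on the general curve of an \emph{arbitrary} subvariety of $\M_g$ that is at least as large as the hyperelliptic locus.

\begin{theoremintro}\label{thm:main}
Let $Z\subseteq\M_g$ be irreducible of dimension $\delta\ge 2g-1$, and let $C\in Z$ be general. Let $L$ be a line bundle on $C$ with $h^0(L)\ge4$, $h^1(L)\ge 4$ and
\[
\Cliff(L)\le \delta/4-27\sqrt g .
\]
Then $|L|$ or $|K_C-L|$ is composed with a pencil, that is, its moving part is the pullback of a complete series on $\PP^1$.
\end{theoremintro}

For large subvarieties, this reduces containment in a Brill--Noether locus to a question about gonality.

\begin{theoremintro}\label{thm:cont}
Let $r\ge3$ and $2r\le d\le g-1$, and let $Z\subseteq \M_g$ be irreducible with
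\[
\dim Z\ge\max\{2g-1,\ 4(d-2r)+108\sqrt g\}.
\]
Then $Z\subseteq\BN{g}{r}{d}$ if and only if $Z\subseteq\BN{g}{1}{\floor{d/r}}$.
\end{theoremintro}

The constants $1/2$ and $1/4$ cannot be increased, and the bound $2g-1$ cannot be lowered; see Remark \ref{rem:sharp}. We have not optimized the terms in $\sqrt g$, and Theorem \ref{thm:dim} has content only for $g\ge 3136$. Our results do not determine the dimension of the remaining loci, which include those with $r\ge3$ and $\rho$ close to zero.

The proof uses no degenerations. If $C$ moves with $\delta$ moduli, then by Arbarello and Cornalba \cite{AC2} the tensors in $H^0(L)\otimes H^0(K_C-L)$ that vanish doubly along the diagonal of $C\times C$ have codimension at most $4g-3-\delta$. When $\Cliff(L)$ is small, one of them has rank at most four. In the main case it defines a map $C\to\PP^3$ with special normal sheaf. We show that such curves, if they move with more than $2g$ parameters, lie on surfaces that have few parameters. We then apply the same result inside the total space of a line bundle on one of these surfaces, and find that the curves cannot have so many parameters after all.

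\subsection*{Outline}
Section \ref{sec:background} collects facts on linear series, families of curves and the Gaussian map. Section \ref{sec:threefolds} treats curves with special normal sheaf in a threefold. Section \ref{sec:surfaces} bounds the families of curves on a surface on which a given line bundle is special. We prove Theorem \ref{thm:main} in Section \ref{sec:main}, and deduce Theorems \ref{thm:dim} and \ref{thm:cont} in Section \ref{sec:dim}.

\section{Background}\label{sec:background}

We work over $\CC$ with $g\ge 3$, and write line bundles additively.

\subsection{Generic points}
All varieties in a given argument are defined over a countable algebraically closed field $\Bbbk\subset\CC$. The \emph{locus} of a complex point $x$ of a $\Bbbk$-variety is the smallest closed $\Bbbk$-subvariety containing $x$. We say that $x$ is a \emph{generic} point of its locus. The locus has dimension $\operatorname{trdeg}_\Bbbk \Bbbk(x)$, and $x$ lies in each of its dense open $\Bbbk$-subsets. In particular, generic smoothness applies at $x$. When we pass to the fiber of a morphism $s$ through $x$, we replace $\Bbbk$ by the algebraic closure of $\Bbbk(s(x))$. Then $x$ is a generic point of the component of the fiber that contains it.

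\subsection{Linear series and gonality}\label{sub:series}
The Clifford index of a line bundle $L$ on a curve $C$ of genus $g$ is
\[
\Cliff(L)=\deg L-2h^0(L)+2=g+1-h^0(L)-h^1(L)=\Cliff(K_C-L).
\]
By a \emph{pencil} we mean a line bundle $A=\pi^*\calO(1)$, where $\pi\colon C\to\PP^1$ is finite. A space of sections is \emph{birational} if it defines a map that is birational onto its image. We call $L$ birational if $H^0(L)$ is.

The locus $\BN{g}{1}{k}$ is irreducible of dimension $2g+2k-5$ for $2\le k\le(g+2)/2$ \cite{AC1}. We say that $C$ \emph{has an irrational quotient} if it admits a map of degree at least two onto a curve of positive genus. Such curves lie in a countable union of subvarieties of dimension at most $2g-2$ \cite[Chapter XXI, Theorem 8.23]{ACG}. So a generic curve of a subvariety of dimension at least $2g-1$ has no irrational quotient.

Suppose that $C$ has no irrational quotient, that $h^0(L)=r+1\ge2$, and that $L$ is not birational. Then the map given by $L$ factors through $\PP^1$. By completeness, the moving part of $|L|$ is the pullback of $|\calO(r)|$. Thus $|L|$ is composed with a pencil $A$, and $r\deg A\le\deg L$.

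\subsection{Families of curves}
Let $X$ be a smooth projective variety. A \emph{family} in $X$ is an irreducible locally closed subvariety $B\subseteq\Hilb(X)$ parametrizing integral curves of geometric genus $g$. We replace $B$ by a dense open subset whenever convenient. So we may assume that $B$ is smooth and that the normalizations form a smooth family $\calC\to B$. The \emph{number of moduli} of $B$ is the dimension of its image in $\M_g$.

For a generic $b\in B$, we write $\Gamma\subset X$ for the corresponding curve and $f\colon C\to X$ for its normalization. Let $N_f=f^*T_X/T_C$ be the normal sheaf, and let $\Nbar_f$ be its quotient by torsion. First order deformations of the pair $(C,f)$ correspond to $H^0(N_f)$, and Serre duality gives
\[
H^1(N_f)^\vee=\Hom(N_f,K_C)=\Hom(\Nbar_f,K_C).
\]
The following lemma is due to Arbarello and Cornalba \cite{AC2}; see also \cite[Chapter XXI]{ACG}.

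\begin{lemma}\label{lem:AC}
The map $T_bB\to H^0(\Nbar_f)$ is injective. If $X$ is a surface and $\dim B>g$, then $H^1(N_f)=0$ and
\[
\dim B\le h^0(N_f)=g-1-K_X\cdot\Gamma .
\]
\end{lemma}

\begin{proof}
Otherwise the kernels form a nonzero subbundle of $T_B$ on an open set. Over an analytic arc tangent to this subbundle, the map $\calC\to X$ has rank one. Then the image curve is constant along the arc, which is impossible in $\Hilb(X)$. On a surface, $\Nbar_f$ is a line bundle. If it has more than $g$ sections it is nonspecial, and Riemann--Roch gives $h^0(N_f)$.
\end{proof}

We call a family \emph{large} if it has more than $g$ moduli and its generic member $C$ has no irrational quotient and satisfies $\gon(C)\ge8\sqrt g$. Since $\gon(C)\le(g+3)/2$, a large family can exist only for $g>200$.

\subsection{The Gaussian map}
We view a tensor $\Phi=\sum s_i\otimes t_i\in H^0(L)\otimes H^0(K_C-L)$ as a section $\Phi(x,y)$ on $C\times C$. Let $R(L)$ be the space of tensors vanishing to order at least two along the diagonal. Locally, this means that $\sum s_it_i=\sum s_i't_i=0$. In other words, $R(L)$ is the kernel of the Gaussian map $\mu_1\colon\ker\mu_0\to H^0(2K_C)$, where $\mu_0$ is the Petri map. Exchanging the factors identifies $R(L)$ with $R(K_C-L)$.

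\begin{lemma}\label{lem:codim}
Let $C$ be a generic point of a subvariety $Z\subseteq\M_g$ of dimension $\delta$. For every line bundle $L$ on $C$, the space $R(L)$ has codimension at most $4g-3-\delta$ in $H^0(L)\otimes H^0(K_C-L)$.
\end{lemma}

\begin{proof}
Work in an \'etale chart of the moduli stack, and let $W$ be the locus of $(C,L)$ in the relative Picard scheme. Near $(C,L)$, the map $W\to Z$ is a smooth map of smooth varieties and $h^0$ is constant on $W$. So every $\xi\in T_CZ\subseteq H^1(T_C)$ lifts to a first order deformation of $(C,L)$ to which all sections of $L$ extend. Such a class $\xi$ annihilates the image of $\mu_1$ (\cite{AC2}, \cite[Chapter XXI, \S5]{ACG}). Hence $\mu_1$ has rank at most $3g-3-\delta$. The map $\mu_0$ has rank at most $g$.
\end{proof}

\begin{lemma}\label{lem:conormal}
Let $V\subseteq H^0(L)$ define a nonconstant map $f\colon C\to\PP^n$, and let $F$ be an effective divisor. A nonzero tensor $\Phi\in R(L)\cap\big(V\otimes H^0(K_C-L-F)\big)$ induces a nonzero map $N_f\to K_C-F$. At a general point $y\in C$, the kernel of this map is given by the hyperplane $\Phi(\cdot,y)=0$.
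\end{lemma}

\begin{proof}
Write $\Phi=\sum s_i\otimes t_i$, where the $s_i=ux_i$ form a basis of $V$ and $u$ is an equation of the base divisor. The sections $ut_i$ define a map $f^*\calO(1)^{\oplus(n+1)}\to K_C-F$. It kills the Euler vector field because $\sum x_it_i=0$, and it kills $T_C$ because $\sum x_i't_i=0$. The last assertion is clear from this description.
\end{proof}

\section{Obstructed curves in threefolds}\label{sec:threefolds}

Throughout this section, $X$ is a smooth projective threefold and $B$ is a family in $X$ such that
\[
\dim B\ge2g+2\qquad\text{and}\qquad H^1(N_f)\ne0
\]
for the generic member. Our aim is to show that the curves of $B$ lie on surfaces, and that these surfaces vary in few parameters.

Put $T=T_bB\subseteq H^0(\Nbar_f)$. If two nonzero maps $\Nbar_f\to K_C$ had different kernels, then $T$ would embed in $H^0(K_C)^{\oplus2}$, which is too small. So all nonzero maps $\Phi\colon\Nbar_f\to K_C$ have the same kernel, a line subbundle $N'\subset\Nbar_f$. In particular,
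\begin{equation}\label{eq:h1}
h^1(N_f)=h^1(\Nbar_f/N').
\end{equation}
Set
\[
T'=T\cap H^0(N'),\qquad \tau=\tau(B)=\dim T/T'=\dim\Phi(T)\le g .
\]

\begin{prop}\label{prop:surface}
There is a dominant rational map $s\colon B\dashrightarrow S\subseteq\Hilb(X)$ with $\dim S=\tau$, such that $s(b)$ is an integral surface $Y_0\supset\Gamma$ with the following properties.
\begin{enumerate}
\item At a general point of $\Gamma$ the surface $Y_0$ is smooth, and its tangent plane is the preimage of $N'$.
\item There is a $\tau$-dimensional space $\calP$ of rational functions on $Y_0$, depending only on $s(b)$, which restricts isomorphically onto $\lambda\cdot\Phi(T)$ for some nonzero rational vector field $\lambda$ on $C$.
\end{enumerate}
\end{prop}

\begin{proof}
For $j=g$ and $j=g+1$, let $\calC^j$ be the $j$-fold fiber product over $B$, and consider the evaluation map $\calC^j\to X^j$. Let $(b,p)=(b,p_1,\dots,p_j)$ be generic. The fiber through $(b,p)$ is smooth at that point; let $E$ be its component through $(b,p)$. The tangent space to $E$ maps isomorphically onto the space $T(-p)$ of sections in $T$ that vanish at all the $p_i$. No nonzero differential vanishes at $g$ general points, so $T(-p)=T'(-p)$. This space has dimension $\dim T'-j\ge1$.

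It follows that $\calC\times_BE\to X$ has rank two at $(b,p,x)$ for generic $x\in C$, and that the image of its differential is the preimage of $N'$. The closure of its image is therefore an integral surface $Y(b,p)\supset\Gamma$ satisfying (1).

Forgetting one of $g+1$ points maps the component $E$ for $j=g+1$ into the component for $j=g$. The corresponding surfaces are then nested, hence equal. So $Y(b,p_1,\dots,p_g)$ does not change when one of the points is replaced by another generic point, and it depends on $b$ alone. This defines $s$, and we let $S$ be the closure of its image.

The map $s$ is constant on the image of $E$, so $\ker ds$ contains $T'(-p)$ for generic $p\in C^g$. These subspaces span $T'$. Indeed, a space $W$ of sections of a line bundle with $\dim W\ge2$ is spanned by its hyperplanes $W(-x)$ for generic $x$, and we apply this $g$ times. Thus $T'\subseteq\ker ds$.

Let $G$ be a rational function on $X\times S$ that is a local equation of the universal surface at its generic point. For $v\in T_{s(b)}S$, let $G_v$ be the restriction to $Y_0$ of the derivative of $G$ along $v$. Let $\calP$ be the space of all the $G_v$. The function $G$ vanishes on the image of $\calC$ in $X\times S$. Differentiating this identity gives
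\[
G_{ds(\xi)}\circ f=-d_XG(\xi)\qquad\text{for }\xi\in T.
\]
By (1), we have $-d_XG=\lambda\Phi$ on $\Nbar_f$ for a nonzero rational vector field $\lambda$. Hence $\ker ds\subseteq T'$. So $\dim S=\tau$, and (2) follows from the same identity.
\end{proof}

Let $Y\to Y_0$ be any resolution, chosen over the algebraic closure of $\Bbbk(s(b))$. Taking strict transforms of the curves in the component of the fiber of $s$ through $b$, we obtain a family $B_Y$ in $Y$ with generic member $C$. It satisfies
\begin{equation}\label{eq:BY}
\dim B_Y=\dim B-\tau,
\end{equation}
and its number of moduli is at least that of $B$ minus $\tau$. We still write $\Gamma$ for the curve on $Y$. It is irreducible and moves, so it is nef.

To bound $\tau$ we use the theorem of Miyaoka and Mori (\cite{MM}, \cite[Theorem II.5.8]{Ko}) in the following form. If $\Gamma$ is a nef integral curve on a smooth projective surface $Y$ and $K_Y\cdot\Gamma<0$, then through each point of $\Gamma$ passes a rational curve $D$ with
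\[
\Gamma\cdot D\le\frac{4\,\Gamma^2}{-K_Y\cdot\Gamma}.
\]

\begin{prop}\label{prop:tau}
Suppose that $B$ is large and that $\dim B-g-\tau\ge4\sqrt g$. Then $Y$ is rational and $\tau\le4\sqrt g+2$.
\end{prop}

\begin{proof}
Choose $Y$ so that $\calP$ defines a morphism, if $\tau\ge2$. Put $t=-K_Y\cdot\Gamma$. By Lemma \ref{lem:AC} and \eqref{eq:BY},
\begin{equation}\label{eq:t}
t\ge\dim B-\tau-g+1>4\sqrt g .
\end{equation}
As $\Gamma$ is nef, all plurigenera of $Y$ vanish, so $Y$ is birationally ruled. Suppose that the base of the ruling is irrational. Then $C$ dominates it, and is isomorphic to it because $C$ has no irrational quotient. So $B_Y$ has no moduli and $B$ has at most $\tau\le g$ moduli, a contradiction. Hence $Y$ is rational.

The group $\Pic(Y)$ is countable, while $\Gamma$ has uncountably many points. So two of the rational curves given by Miyaoka and Mori are linearly equivalent and cut out different divisors on $C$. Therefore
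\[
8\sqrt g\le\gon(C)\le 4\Gamma^2/t,\qquad\text{that is,}\qquad \Gamma^2\ge2t\sqrt g .
\]

We may assume $\tau\ge2$. Let $P$ be the pullback of the hyperplane class under the morphism $Y\to\PP^{\tau-1}$ given by $\calP$. By Proposition \ref{prop:surface}(2), this morphism restricts on $C$ to the map given by $\Phi(T)\subseteq H^0(K_C)$. So $P\cdot\Gamma\le2g-2$.

If the image of $Y$ is a curve, it is rational of degree at least $\tau-1$. Then $(\tau-1)\gon(C)\le2g-2$, and we are done. If the image is a surface, it has degree at least $\tau-2$, and the Hodge index theorem gives
\[
\tau-2\le P^2\le\frac{(P\cdot\Gamma)^2}{\Gamma^2}\le\frac{2g\sqrt g}{t}.
\]
With \eqref{eq:t}, this yields $\tau\le2+g/2$. Since $\dim B\ge2g+2$, the first inequality in \eqref{eq:t} now gives $t>g/2$. Substituting again, we get $\tau\le2+4\sqrt g$.
\end{proof}

\section{Special line bundles coming from surfaces}\label{sec:surfaces}

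One expects the speciality of a line bundle $M$ on a curve to impose $h^0(M)$ conditions, once a section of the residual bundle is chosen. For large families on a surface, we show that all but $O(\sqrt g)$ of these conditions are independent. The reason is that a dependence among them is the same thing as an obstructed curve in the total space of $M$.

\begin{prop}\label{prop:cost}
Let $M$ be a line bundle on a smooth projective surface $Y$, and let $B$ be a large family in $Y$ with $\dim B\ge2g-4\sqrt g$. If $h^1(f^*M)>0$ for the generic member, then
\[
\dim B+h^1(f^*M)+(K_Y+M)\cdot\Gamma<2g-2+8\sqrt g .
\]
\end{prop}

\begin{proof}
Let $X$ be the $\PP^1$-bundle over $Y$ compactifying the total space of $M$. A section $u\in H^0(f^*M)$ lifts $f$ to a map $f_u\colon C\to X$. This map is birational onto its image, and the image determines $u$. There is an exact sequence
\[
0\to f^*M\to N_{f_u}\to N_f\to0 .
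\]
Its coboundary $\partial_u\colon H^0(N_f)\to H^1(f^*M)$ sends a first order deformation of $(C,f)$ to the obstruction to extending $u$ along it. In particular, $\partial_u$ is linear in $u$. It vanishes on $T_bB$, because $h^0(f^*M)$ is constant near $b$.

Fix a nonzero $q\in\Hom(f^*M,K_C)=H^1(f^*M)^\vee$, and let
\[
U=\{u\in H^0(f^*M)\mid q\circ\partial_u=0\}.
\]
This is the left kernel of a bilinear pairing between $H^0(f^*M)$ and $H^0(N_f)/T_bB$. By Lemma \ref{lem:AC} and Riemann--Roch,
\begin{align*}
\dim U&\ge h^0(f^*M)-h^0(N_f)+\dim B\\
&=\dim B+h^1(f^*M)+(K_Y+M)\cdot\Gamma-(2g-2).
\end{align*}
So it suffices to show that $\dim U<8\sqrt g$. Suppose not.

Since $H^1(N_f)=0$, we have $H^1(N_{f_u})=\operatorname{coker}\partial_u$. By duality, for $u\in U$ the map $q$ extends to a map $\Phi\colon N_{f_u}\to K_C$. Take $u\in U$ generic over a field of definition of $b$ and $q$, and let $B'$ be the family in $X$ given by the locus of $f_u(C)$. It dominates $B$, and its fiber over $b$ contains a dense open subset of $U$. So $B'$ is large, and
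\[
\dim B'\ge\dim B+\dim U\ge2g+4\sqrt g .
\]
As $\tau(B')\le g$, Proposition \ref{prop:tau} applies and gives $\tau(B')\le4\sqrt g+2$.

On the other hand, the tangent space to $B'$ contains $U\subseteq H^0(f^*M)$. On this subspace $\Phi$ is multiplication by $q$, which is injective. Thus $\tau(B')\ge\dim U\ge8\sqrt g$, a contradiction.
\end{proof}

\section{Linear series of small Clifford index}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. The curves for which its conclusion fails form a constructible set, so we may take $C$ to be a generic point of $Z$. Then $C$ has no irrational quotient. Write $K=K_C$ and
\[
\gamma=\delta/4-27\sqrt g,\qquad m=\lceil12\sqrt g\,\rceil .
\]
Since $g\le(\delta+1)/2$, we have
\begin{equation}\label{eq:delta}
\delta\ge g+2\gamma+54\sqrt g-\tfrac12 .
\end{equation}
Any line bundle $L$ with $\Cliff(L)\le\gamma$ satisfies
\begin{equation}\label{eq:count}
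4\big(h^0(L)+h^1(L)-2m-4\big)\ge4g-\delta+12\sqrt g-20>4g-3-\delta .
\end{equation}

We argue by contradiction. By \S\ref{sub:series}, we may \emph{assume throughout this section that $C$ has a line bundle $L$ with $h^0(L),h^1(L)\ge4$ and $\Cliff(L)\le\gamma$, such that both $L$ and $K-L$ are birational.}

\subsection{Reductions}
We first show that $C$ has large gonality.

\begin{lemma}\label{lem:gon}
We have $\gon(C)\ge8\sqrt g$.
\end{lemma}

\begin{proof}
Let $\pi\colon C\to\PP^1$ have degree $k=\gon(C)$. It has no nontrivial factorization, since an intermediate curve would be rational. Write $\pi_*L=\bigoplus_{i=1}^k\calO(e_i)$ with $e_1\ge\dots\ge e_k$, so that $\pi_*(K-L)=\bigoplus\calO(-2-e_i)$. Let $\ell$ be the number of non-negative $e_i$. Exchanging $L$ and $K-L$ if necessary, we may assume $\ell\le k/2$. As $L$ is birational, $\ell\ge2$. From $h^0(L)=\sum_{i\le\ell}(e_i+1)$ we get
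\[
e_1+e_2+2\ge 2h^0(L)/\ell\ge4h^0(L)/k .
\]

The map $\pi^*(\calO(e_1)\oplus\calO(e_2))\to L$ defines a lift of $\pi$ to the ruled surface $Y$ of rank one quotients of $\calO(e_1)\oplus\calO(e_2)$. The two summands are independent over the function field of $\PP^1$, so the image $\Gamma$ is not a section. Hence the lift is birational onto $\Gamma$. The tautological class has degree at most $\deg L$ on $\Gamma$, and therefore
\[
-K_Y\cdot\Gamma\le2\deg L-(e_1+e_2-2)k\le2\deg L-4h^0(L)+4k\le2\gamma+4k-4 .
\]
The locus of $\Gamma$ in $\Hilb(Y)$ has dimension at least $\delta>g$. Lemma \ref{lem:AC} gives $\delta\le g+2\gamma+4k-5$, and \eqref{eq:delta} yields $k>13\sqrt g$.
\end{proof}

In particular, the locus of any birational image of $C$ in a smooth projective variety defined over $\Bbbk$ is a large family.

\begin{lemma}\label{lem:cases}
After changing $L$, keeping $\Cliff(L)\le\gamma$, we are in one of the following cases.
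\begin{itemize}
\item[\textup{(I)}] $L$ is birational and $4\le h^0(L)\le m+3$.
\item[\textup{(II)}] $h^0(L),h^1(L)\ge m+4$, and every pencil $A$ satisfies $h^0(L-A)\le m$ or $h^0(K-L-A)\le m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of line bundles with $h^0,h^1\ge m+1$. If the given $L$ is not in $\mathcal S$, then $L$ or $K-L$ satisfies (I). Otherwise, replace $L$ by an element of $\mathcal S$ of minimal Clifford index, and of minimal degree among these. Both $L$ and $K-L$ are birational by \S\ref{sub:series}, because $m\gon(C)>2g-2$. If one of them has at most $m+3$ sections, it satisfies (I).

In the remaining case, suppose that a pencil $A$ violates (II). Then $L-A$ and $L+A$ both lie in $\mathcal S$. The base point free pencil trick gives $h^0(L-A)+h^0(L+A)\ge2h^0(L)$, that is,
\[
\Cliff(L-A)+\Cliff(L+A)\le2\Cliff(L).
\]
So $L-A$ also has minimal Clifford index, contrary to the minimality of $\deg L$.
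\end{proof}

Fix such an $L$. Fix also an effective divisor $F$ of degree $m$ on $C$, generic over a field of definition of $C$ and $L$. The locus of the pair $(C,F)$ then has dimension $\delta+m$.

\begin{lemma}\label{lem:space}
Let $f\colon C\to\PP^3$ be nondegenerate and birational onto its image, and let $\Phi\colon N_f\to K-F$ be nonzero. After composing $f$ with a generic projectivity, its locus $B$ satisfies the hypotheses of Section \ref{sec:threefolds}. The surface $Y$ is rational, the family $B_Y$ is large, and
\[
\dim B_Y\ge\delta+13-4\sqrt g,\qquad \dim B_Y+h^1(N_f)\ge2g-2+8\sqrt g .
\]
\end{lemma}

\begin{proof}
The curve $f(C)$ has finite stabilizer in $\mathrm{PGL}_4$, so $\dim B\ge\delta+15>2g+2$. Also $\tau\le h^0(K-F)=g-m$, so $\dim B-g-\tau\ge m$. By Proposition \ref{prop:tau}, the surface $Y$ is rational and $\tau\le4\sqrt g+2$. With \eqref{eq:BY} this gives the first inequality. Moreover $B_Y$ has at least $\delta-\tau>g$ moduli, so it is large.

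The pair $(b,[\Phi])$ is a point of a projective bundle over $B$ of total dimension $\dim B+h^1(N_f)-1$. It determines $(C,F)$ up to finitely many choices, because $F$ is contained in the zero divisor of $\Phi\colon \Nbar_f\to K$. Hence
\[
\dim B+h^1(N_f)\ge\delta+m+1\ge 2g+12\sqrt g .
\]
Subtracting $\tau$ gives the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We show that neither case of Lemma \ref{lem:cases} can occur.

\smallskip
\textbf{Case I.} A general four-dimensional subspace $V\subseteq H^0(L)$ is birational. The space $V\otimes H^0(K-L-F)$ has dimension at least
\[
4(h^1(L)-m)\ge4\big(h^0(L)+h^1(L)-2m-3\big).
\]
By \eqref{eq:count} and Lemma \ref{lem:codim}, it contains a nonzero element of $R(L)$. So Lemmas \ref{lem:conormal} and \ref{lem:space} apply to the map defined by $V$.

Let $H$ be the pullback to $Y$ of the hyperplane class, and let $D\in|H|$ be a smooth irreducible curve. The surface $Y_0$ is not a plane, so $H^2\ge2$ and $K_D+H|_D$ has a nonzero section. This section lifts to $K_Y+2H$, as $H^1(K_Y+H)=0$ by Kawamata--Viehweg vanishing. Since $\Gamma$ is nef,
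\[
-K_Y\cdot\Gamma\le2H\cdot\Gamma\le2\deg L\le2(\gamma+2m+4).
\]
Lemma \ref{lem:AC} now gives
\[
\delta+13-4\sqrt g\le\dim B_Y\le g+2\gamma+4m+7 .
\]
Thus $\delta\le g+2\gamma+52\sqrt g-2$, contradicting \eqref{eq:delta}.

\smallskip
\textbf{Case II.} In $H^0(L-F)\otimes H^0(K-L-F)$, the tensors of rank at most four form a closed cone of dimension $4(h^0(L)+h^1(L)-2m-4)$. By \eqref{eq:count} and Lemma \ref{lem:codim}, this cone contains a nonzero $\Phi\in R(L)$. Let
\[
V\subseteq H^0(L-F),\qquad V'\subseteq H^0(K-L-F)
\]
be the smallest subspaces with $\Phi\in V\otimes V'$. Their common dimension is the rank of $\Phi$. It is at least two, since $\Phi$ vanishes on the diagonal. A space of dimension two is never birational, so there are three possibilities.

\smallskip
\emph{(a) The rank is three and $V$, $V'$ are birational.} Then $V$ defines a plane curve with $H^1(N_f)\ne0$, by Lemma \ref{lem:conormal}. Its locus has dimension at least $\delta>g$, contradicting Lemma \ref{lem:AC}.

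\smallskip
\emph{(b) The rank is four and $V$, $V'$ are birational.} Apply Lemmas \ref{lem:conormal} and \ref{lem:space} to the map $f$ defined by $V$. Choose the resolution $\varphi\colon Y\to Y_0\subset\PP^3$ so that the Gauss map is a morphism on $Y$. There is then a line bundle quotient $\varphi^*T_{\PP^3}\to M$ whose kernel contains $T_Y$ and agrees with it generically. By Proposition \ref{prop:surface}(1), the pullback of $M$ to $C$ is $\Nbar_f/N'$. By \eqref{eq:h1}, its first cohomology has dimension $h^1(N_f)$.

By Lemma \ref{lem:conormal}, the Gauss map restricts on $C$ to $y\mapsto[\Phi(\cdot,y)]$. This is the map defined by $V'$, so it is birational onto its image. The image of the Gauss map thus contains an irrational curve. Since $Y$ is rational, that image is a surface. It follows that the second fundamental form $\operatorname{Sym}^2T_Y\to M$ is generically nondegenerate. This form is regular on all of $Y$: locally it is given by the images in $M$ of the second derivatives of $\varphi$. Its determinant is therefore a nonzero section of $2(K_Y+M)$, and so $(K_Y+M)\cdot\Gamma\ge0$.

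Proposition \ref{prop:cost}, applied to $B_Y$ and $M$, gives
\[
\dim B_Y+h^1(N_f)<2g-2+8\sqrt g,
\]
contradicting Lemma \ref{lem:space}.

\smallskip
\emph{(c) One of $V$, $V'$ is not birational.} Condition (II) is symmetric in $L$ and $K-L$, so we may assume that it is $V$. The map defined by $V$ factors through a cover $\pi\colon C\to\PP^1$, which we may choose to have no nontrivial factorization. Put $A=\pi^*\calO(1)$. Then $V\subseteq u\cdot\pi^*H^0(\calO(j))$ for some $j$ and some $u\in H^0(L-F-jA)$. Hence
\[
\Phi(x,y)=u(x)\,\Psi(\pi(x),y)\qquad\text{with}\qquad \Psi\in H^0\big(\PP^1\times C,\ \calO(j)\boxtimes(K-L-F)\big).
\]
The section $\Psi$ vanishes doubly along the graph of $\pi$, which has class $\calO(1)\boxtimes A$. So $j\ge2$, and
\begin{equation}\label{eq:eff}
L-2A-F\quad\text{and}\quad K-L-2A-F\quad\text{are effective.}
\end{equation}

Suppose first that $h^0(2A)=3$. The tangent space at $\pi$ to the scheme of maps $C\to\PP^1$ is $H^0(2A)$, so the $\mathrm{PGL}_2$-orbit of $\pi$ is open. Then $A$ is defined over the algebraic closure of a field of definition of $C$, and $F$ is generic with respect to both $L$ and $A$. So \eqref{eq:eff} forces $h^0(L-A)>m$ and $h^0(K-L-A)>m$, contrary to (II).

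Suppose now that $h^0(2A)\ge4$. A section of $2A$ that is not pulled back from $\PP^1$ lifts $\pi$ to a map $f$ from $C$ to the total space of $\calO(2)$, which is an open subset of the Hirzebruch surface $Y=\mathbb F_2$. The image $\Gamma$ is not a section, so $f$ is birational onto $\Gamma$. Its locus $B$ is a large family with $\dim B\ge\delta$. Let $M$ be the pullback of $\calO(4)$ to $Y$. The bundle $K_Y+M$ is trivial on the total space of $\calO(2)$, so $(K_Y+M)\cdot\Gamma=0$.

We have $f^*M=4A$, and by \eqref{eq:eff} some nonzero section $q$ of $K-4A$ vanishes on $F$. As in Lemma \ref{lem:space}, the pair $(b,[q])$ determines $(C,F)$ up to finitely many choices. Therefore
\[
\dim B+h^1(f^*M)\ge\delta+m+1\ge2g+12\sqrt g .
\]
This contradicts Proposition \ref{prop:cost}, and completes the proof of Theorem \ref{thm:main}. \qed

\section{Dimensions of Brill--Noether loci}\label{sec:dim}

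We begin by bounding the degree of the pencil produced by Theorem \ref{thm:main}.

\begin{lemma}\label{lem:degree}
Let $L$ have degree $d\le g-1$ and $h^0(L)\ge r+1\ge2$. If $|L|$ or $|K_C-L|$ is composed with a pencil $A$, then $\deg A\le\floor{d/r}$.
\end{lemma}

\begin{proof}
Let $L'$ be the bundle composed with $A$, and put $r'=h^0(L')-1$. Since $h^1(L)\ge h^0(L)$, we have $r'\ge r$. Also $0\le\Cliff(L')=\Cliff(L)\le d-2r$. Hence
\[
\deg A\le\frac{\deg L'}{r'}=2+\frac{\Cliff(L')}{r'}\le2+\frac{d-2r}{r}=\frac dr.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
One implication follows from $\BN{g}{1}{\floor{d/r}}\subseteq\BN{g}{r}{d}$. Conversely, suppose that $Z\subseteq\BN{g}{r}{d}$. A general $C\in Z$ has a line bundle $L$ of degree $d$ with $h^1(L)\ge h^0(L)\ge r+1\ge4$. It satisfies
\[
\Cliff(L)\le d-2r\le\tfrac14\dim Z-27\sqrt g .
\]
By Theorem \ref{thm:main} and Lemma \ref{lem:degree}, the curve $C$ lies in the closed set $\BN{g}{1}{\floor{d/r}}$.
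\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Put $k=\floor{d/r}$. We have $2\le k\le2+(d-2r)\le(g+2)/2$. So $\BN{g}{1}{k}$ is an irreducible subvariety of $\BN{g}{r}{d}$ of dimension $2g+2k-5\ge2g-1$. For $r=1$ there is nothing more to prove. Let $r\ge 2$, and let $Z$ be a component of $\BN{g}{r}{d}$ with $\dim Z\ge2g-1$.

If $r\ge3$, then $4(d-2r)+108\sqrt g\le2g-1$. Theorem \ref{thm:cont} gives $Z=\BN{g}{1}{k}$.

Let $r=2$, and suppose that $Z\ne\BN{g}{1}{k}$. By \S\ref{sub:series} and Lemma \ref{lem:degree}, a generic $C\in Z$ has a birational line bundle of degree $d$. So it has a birational plane model of degree at most $d$. After a generic projectivity, the locus of this model has dimension at least $\dim Z+8$. Lemma \ref{lem:AC} gives $\dim Z\le3d+g-9$. Since $d<(g+3)/2$, this is less than $2g+d-6\le2g+2k-5$.
\end{proof}

\begin{remark}\label{rem:sharp}
The main terms in our bounds are optimal.
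\begin{enumerate}
\item For $r=2$, $\rho<0$ and $d>g/2+2$, nodal plane curves have $3d+g-9$ moduli \cite{Se}. This exceeds $2g+2\floor{d/2}-5$. So the formula of Theorem \ref{thm:dim} fails for nets as soon as $d-2r>g/2-2$ and $\rho<0$.
\item For $r=3$ and $3g/5+3<d<3g/4+3$, with $g$ large, the locus $\BN{g}{3}{d}$ has a component of the expected dimension $\delta=4d-15$ \cite{Pf2}. This exceeds $\dim\BN{g}{1}{\floor{d/3}}$. By Lemma \ref{lem:degree}, the conclusion of Theorem \ref{thm:main} fails on this component for a line bundle of Clifford index at most $d-6=(\delta-9)/4$. So the term $27\sqrt g$ cannot be replaced by $2$.
\item Bielliptic curves have $2g-2$ moduli. They carry a $g^r_{2r+2}$ for every $r$, and have gonality four when $g\ge6$. So Theorem \ref{thm:cont}, and with it Theorem \ref{thm:main}, fails for subvarieties of dimension $2g-2$.
\end{enumerate}
\end{remark}

\end{document}
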